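\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb R}
\def\Om{\Omega}
\def\pom{\partial\Omega}
\def\bom{\overline\Omega}
\def\vp{\varphi}
\def\eps{\varepsilon}
\def\A{\mathcal A}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\bS{\overline S[\varphi,\Omega]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\title[The first boundary value problem]{Classical solutions of the first boundary value problem for Abreu's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first boundary value problem for Abreu's equation has a unique classical solution in every dimension. More precisely, the maximizer of the energy functional is smooth in the interior, is $C^1$ up to the boundary, and attains the prescribed gradient there. In dimension 2 it is smooth up to the boundary when the data are. The same results hold for the prescribed affine mean curvature equation. The main ingredient is a lower bound for the Hessian determinant at the boundary.
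\end{abstract}

\maketitle

\section{Introduction}

Abreu's equation
\begin{equation}\label{abreu}
\sum_{i,j=1}^n\frac{\p^2u^{ij}}{\p x_i\p x_j}=f
\end{equation}
prescribes the scalar curvature of a toric K\"ahler metric \cite{Ab,D}. Here $u$ is convex in a bounded domain $\Om\subset\R^n$ and $(u^{ij})=(D^2u)^{-1}$. It is the case $\theta=0$ of
\begin{equation}\label{eq}
U^{ij}w_{ij}=f,\qquad w=[\det D^2u]^{\theta-1},\qquad 0\le\theta<\tfrac1n,
\end{equation}
where $(U^{ij})$ denotes the cofactor matrix of $D^2u$. The case $\theta=\frac1{n+2}$ is the prescribed affine mean curvature equation. Equation \eqref{eq} is the Euler equation of
\[
J_\theta(u)=\int_\Om G(\det D^2u)\,dx-\int_\Om fu\,dx,
\]
with $G(d)=\log d$ for $\theta=0$ and $G(d)=d^\theta/\theta$ for $\theta>0$. Its {\it first boundary value problem} is
\begin{equation}\label{bc}
u=\vp,\qquad Du=D\vp\qquad\text{on }\pom.
\end{equation}
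Throughout, $\vp$ is smooth and uniformly convex in a neighborhood of $\bom$. As $\Om$ need not be convex, we make this precise: for some $c_0>0$,
\begin{equation}\label{uc}
\vp(x)\ge \ell_z(x)+c_0|x-z|^2
\end{equation}
for all $x,z$ in that neighborhood, where $\ell_z(x)=\vp(z)+D\vp(z)\cdot(x-z)$.

The relaxed form of \eqref{eq}, \eqref{bc} studied in \cite{TW2,Z} is to maximize $J_\theta$ in
\[
\bS=\{v\in C^0(\bom)\ |\ v\text{ convex},\ v=\vp\text{ on }\pom,\ N_v(\Om)\subset D\vp(\bom)\},
\]
or in $S[\vp,\Om]=\bS\cap C^2(\Om)$. Here $N_v$ is the normal mapping, and $J_\theta(v)$ is defined through the almost everywhere Hessian $\p^2v$.

We prove two theorems.

\begin{theo}\label{T1}
Let $n\ge2$ and $0\le\theta<1/n$. Let $\Om\subset\R^n$ be a bounded smooth domain and $f\in C^\infty(\Om)\cap L^\infty(\Om)$. Then $J_\theta$ has a unique maximizer $u$ in $\bS$. It belongs to $C^\infty(\Om)\cap C^1(\bom)$, solves \eqref{eq}, \eqref{bc}, and satisfies
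\[
\det D^2u\ge c\quad\text{in }\Om,
\]
where $c>0$ depends only on $n,\theta,\Om,\vp$ and $\sup|f|$. It is the only locally uniformly convex solution of \eqref{eq}, \eqref{bc} in $C^4(\Om)\cap C^1(\bom)$.
\end{theo}

\begin{theo}\label{T2}
If moreover $n=2$, then $D^2u$ is uniformly positive definite and $u\in W^{4,p}(\Om)$ for all $p<\infty$. If also $f\in C^\infty(\bom)$, then $u\in C^\infty(\bom)$.
\end{theo}

For Abreu's equation with $n=2$, B.~Zhou \cite{Z} proved that the maximizer is smooth in the interior. Theorem \ref{T1} removes the restriction on the dimension. It also shows that the maximizer attains the boundary gradient, which was not proved in \cite{Z}. We do not know whether Theorem \ref{T2} holds for $n\ge3$.

Zhou's theorem is modeled on the work of Trudinger and Wang \cite{TW2} on the affine Plateau problem. For $\theta=\frac1{n+2}$ they proved interior regularity when $n=2$, and in all dimensions for strictly convex maximizers. It is reported in \cite{Z} that they later obtained regularity in higher dimensions. We have not seen that work, and claim no priority for interior regularity at this exponent. Boundary regularity for the variational problem is listed as an open problem in \cite{TW3}. Liu and Zhou \cite{LZ} treated an obstacle version for $n=2$ and $0\le\theta\le\frac14$.

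More is known when $w$ is prescribed on the boundary instead of $Du$. For this {\it second boundary value problem} see \cite{TW3,CW,Le,KLWZ}, and for Abreu's equation with degenerate boundary conditions see \cite{D,CLS,CHLS}. In those problems the maximum principle bounds $w$ from above. Under \eqref{bc} the boundary values of $w$ are unknown, and our main task is to estimate them.

From \cite{TW2} we take the penalty method, and from \cite{Z} the idea of modifying the functional where the determinant is small. Our modification, given in Section 2, forces $\det D^2u>\delta$. Section 3 contains the interior estimates and Section 4 the strict convexity. In Section 5 we solve the modified problem by a periodic approximation.

The key estimate is in Section 6. Roughly, a maximum principle for a quantity like $(\det D^2u)^{1/2}x_n/u_n$ shows that $\det D^2u\ge m$ near a boundary point implies $u_{nn}\ge c\sqrt m$ there. This gives back $\det D^2u\ge c\sqrt m$, and so a bound independent of $\delta$. The argument is in the spirit of Miranda's maximum principle for biharmonic functions \cite{M}. In Section 7 a local form of the estimate rules out a jump of the gradient at $\pom$. Theorem \ref{T2} is proved in Section 8 by two further maximum principles with sharp constants.

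\section{A modified functional}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n,\theta,\Om,\vp$ and $\sup|f|$. We write $d=\det D^2u$, and fix a smooth defining function $\rho$ of $\Om$, positive in $\Om$.

We first extend $\vp$. For a small neighborhood $V$ of $\bom$ and large $C$, the function
\[
\max\Big\{\sup_{z\in V}\big(\ell_z(x)+c_0|x-z|^2\big),\ 2c_0|x|^2-C\Big\}
\]
is uniformly convex and equals $\vp$ in $V$. Mollify it, and patch it to $\vp$ near $\bom$ by a cut-off function supported in $V$. The result differs from $2c_0|x|^2$ by a constant outside a ball. We may therefore assume that $\vp$ is smooth and uniformly convex in $\R^n$, and that $\vp-2c_0|x|^2$ is periodic with a fundamental cube $Q\supset\supset\Om$.

We identify $\bS$ with the set of convex functions on $\R^n$ that equal $\vp$ outside $\Om$. To justify this, let $v\in\bS$ and $z\notin\bom$. A negative minimum of $v-\ell_z$ would give $D\vp(z)\in N_v(\Om)\subset D\vp(\bom)$, which is impossible. So $v\ge\ell_z$ for all $z\notin\Om$, and the extension of $v$ by $\vp$ is convex. The converse follows from the strict convexity of $\vp$. In particular $\bS$ is uniformly Lipschitz on $Q$.

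Let $\delta_0=2^{-n-1}\min\det D^2\vp$ and $0\le\delta\le\delta_0$. We replace $G(d)$ by $G(d-\delta)$. The Euler operator becomes
\[
\A_\delta u=U^{ij}w_{ij}=\p_{ij}a^{ij},\qquad w=(d-\delta)^{\theta-1},\qquad a^{ij}=wU^{ij},
\]
where we used $\p_iU^{ij}=0$. The function $r\mapsto G(\det r-\delta)$ is strictly concave on the convex set $\{r>0,\ \det r>\delta\}$. Indeed, with $\hat\xi=r^{-1/2}\xi r^{-1/2}$, its second derivative in the direction $\xi$ is at most
\begin{equation}\label{conc}
wd\,\big[\theta(\operatorname{tr}\hat\xi)^2-|\hat\xi|^2\big]\le-(1-n\theta)\,wd\,|\hat\xi|^2.
\end{equation}
We also have
\begin{equation}\label{coer}
\mathcal E[u]:=a^{ij}(\vp-u)_{ij}\ge\tfrac12a^{ij}\vp_{ij}-2nd^\theta,
\end{equation}
because $u^{ij}\vp_{ij}\ge2n$ if $d\le2\delta_0$, and $wd\le2d^\theta$ otherwise. For a convex function with bounded gradient, $\int d\le C$, and so $\int_Ed^\theta\le C|E|^{1-\theta}$.

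We call $u\in\bS\cap C^\infty(\Om)$ a {\it $\delta$-solution} if
\begin{itemize}
\item[(a)] $u$ is strictly convex in $\R^n$, $d>\delta$ in $\Om$, and $\inf_\Om d>0$;
\item[(b)] $\A_\delta u=f$ in $\Om$;
\item[(c)] $a^{ij}\in L^1(\Om)$ and $\int_\Om\mathcal E[u]\le\int_\Om f(\vp-u)$.
\end{itemize}
By \eqref{coer}, $a^{ij}u_{ij}$ is then integrable. Condition (c) serves as a weak form of the gradient boundary condition.

Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi'=1$ on $[2,\infty)$, and put $\chi_\eta(t)=\eta\chi(t/\eta)$. The first lemma reduces Theorem \ref{T1} to the construction of a classical solution.

\begin{lem}\label{verif}
Let $u\in C^4(\Om)\cap C^1(\bom)$ be a locally uniformly convex solution of \eqref{eq}, \eqref{bc}. Then $u$ is the unique maximizer of $J_\theta$ in $\bS$.
\end{lem}

\begin{proof}
The extension of $u$ by $\vp$ is $C^1$ and has monotone derivative on every line, so $u\in\bS$. Let $v\in\bS$ and $\eps>0$. Since $v\ge\vp-C\rho^2$ and $u=\vp+o(\rho)$, there is $\xi\in C_0^\infty(\Om)$ such that $h=v-u+\eps\rho+\xi$ is positive in $\Om$. The function $\chi_\eta(h)$ has compact support in $\Om$, and its distributional Hessian is at least $\chi_\eta'(h)\p^2h$. Hence
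\[
\int_\Om\chi_\eta'(h)\,a^{ij}\p_{ij}h\le\int_\Om f\chi_\eta(h).
\]
Note that $a^{ij}u_{ij}=nd^\theta\in L^1$. Taking $v=\vp$ and $\eps$ small, and letting $\eta\to0$, we get $a^{ij}\in L^1$. For general $v$ we let $\eta\to0$, cancel the terms in $\xi$ by the equation, and let $\eps\to0$. This gives
\[
\int_\Om a^{ij}(\p_{ij}v-u_{ij})\le\int_\Om f(v-u).
\]
By \eqref{conc}, $J_\theta(v)\le J_\theta(u)$. In particular $J_\theta(u)$ is finite, and equality forces $\p^2v=D^2u$ almost everywhere. In that case $v-u$ is locally convex in $\Om$. It vanishes on $\pom$, so $v\le u$. Its inner normal derivative is nonnegative, so $v\ge u$.
\end{proof}

The second lemma is a comparison principle for $w$ that needs no boundary values of $w$.

\begin{lem}\label{comp}
Let $u$ be a $\delta$-solution. Let $\psi\in C^\infty(\bom)$ satisfy $\psi-\vp=O(\rho^2)$ and $\psi<u$ in $\Om$, and let $0\le\beta\in C^2(\Om)$. Suppose that on the set $\{w>\beta\}$,
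\[
U^{ij}\beta_{ij}\le f,\qquad D^2\psi>0,\qquad \det D^2\psi>d.
\]
Then $w\le\beta$ in $\Om$.
\end{lem}

\begin{proof}
The functions $\chi_\eta'(\rho)(\psi-\vp)$ have compact support and uniformly bounded Hessians. Using them as test functions, we get $\int a^{ij}(\psi-\vp)_{ij}=\int f(\psi-\vp)$. So by (c), $g=u-\psi$ satisfies $\int a^{ij}g_{ij}\ge\int fg$. Testing the equation with $\chi_\eta(g)$, we find that as $\eta\to0$,
\[
I_\eta:=\int\chi_\eta''(g)a^{ij}g_ig_j=\int f\chi_\eta(g)-\int\chi_\eta'(g)a^{ij}g_{ij}\longrightarrow\int fg-\int a^{ij}g_{ij}\le0 .
\]
Thus $I_\eta\to0$. The function $\zeta=(w-\beta)^+$ is a weak subsolution of $\p_i(U^{ij}\p_j\,\cdot)$, and $0\le\zeta\le w$. Therefore
\[
0\le\int\zeta U^{ij}(\chi_\eta(g))_{ij}\le\int\chi_\eta'(g)\zeta U^{ij}g_{ij}+I_\eta,
\]
and in the limit $\int\zeta U^{ij}g_{ij}\ge0$. But $U^{ij}g_{ij}=d(n-u^{ij}\psi_{ij})<0$ where $\zeta>0$, by the arithmetic-geometric mean inequality. Hence $\zeta=0$.
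\end{proof}

\section{Interior estimates}

Let $u$ be a smooth convex solution of $\A_\delta u=f$. We write $y=Du$, $F=\log d$, and
\[
Lh=u^{ij}h_{ij},\qquad \ip{\nabla g}{\nabla h}=u^{ij}g_ih_j .
\]
Norms of gradients written with $\nabla$ refer to this inner product, while $D$ denotes the Euclidean gradient. For a function $k$ of $y$ put $L^*k=u_{ij}k_{y_iy_j}$. Then
\begin{equation}\label{dual}
Lk=L^*k+\ip{\nabla F}{\nabla k},\qquad \ip{\nabla h}{\nabla k}=D_xh\cdot D_yk.
\end{equation}
The Legendre transform $u^*=x\cdot y-u$ satisfies $D_yu^*=x$ and $L^*u^*=n$.

As a function of $w$, $d^{\theta-1}$ has derivative $(1-\delta/d)^{2-\theta}\in(0,1]$ and is concave. Hence $U^{ij}(d^{\theta-1})_{ij}\le|f|$. With $M=1+2\sup|f|$ we obtain
\begin{equation}\label{LF}
LF\ge(1-\theta)|\nabla F|^2-Md^{-\theta}.
\end{equation}

The following is a weighted version of the determinant estimate of Trudinger and Wang \cite{TW1,TW2}, which is the case $t\equiv1$. We write $x=(x',x_n)$ and $y=(y',y_n)$.

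\begin{lem}\label{upper}
Let $h=\ell-u$ with $\ell$ affine. Suppose that $u$ is smooth on the closure of a bounded open set $O$, that $h>0$ in $O$, and that $h=0$ on $\p O$. Let $t\equiv1$ or $t=x_n$, and assume that on $\overline O$
\[
0<t\le\min\{b,\Lambda\},\qquad h+|D_{x'}h|^2\le\Lambda t,\qquad |h_n|\le\Lambda .
\]
Then $h^nd\le Cb\,t^{n-2}$ in $O$, where $C=C(n,\theta,M,\Lambda)$.
\end{lem}

\begin{proof}
We may assume $\ell=0$. Put $E_1=\kappa|y'|^2/t$ and $E=E_1+\kappa y_n^2$, with $\kappa>0$ so small that $E\le\frac12-\theta$. Consider a maximum point of
\[
T=F+n\log h-(n-2)\log t+E.
\]
It suffices to show that $h^nt^{2-n}d\le Cb$ there. This is clear if $d\le1$, so let $d>1$. Set
\begin{gather*}
\tau=\nabla\log t,\qquad e=E_{y_i}\nabla y_i,\qquad R=u_{ij}E_{y_iy_j},\\
q=n-2+E_1,\qquad B=n\nabla\log h-q\tau .
\end{gather*}
At the maximum point $\nabla F=-B-e$. Since $\ip{\nabla y_i}{\nabla t}=0$ for $i<n$, we have $LE=R+\ip{\nabla F}{e}+2E_1|\tau|^2$. By \eqref{LF},
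\begin{align*}
0\ge LT\ge{}&\big[(1-\theta)|B|^2+q|\tau|^2-n|\nabla\log h|^2\big]\\
&+(1-2\theta)\ip Be-\theta|e|^2+R-n^2/h-M.
\end{align*}
The bracket is nonnegative by the Cauchy--Schwarz inequality, because $n\nabla\log h=B+q\tau$ and $\frac1{1-\theta}+q\le n$. By \eqref{dual},
\[
\ip Be=-2nE/h-2\kappa qy_nt_n/t\ge-C/h.
\]
As $E$ is a positive quadratic form in $y$, we have $|e|^2\le2ER\le R$. It follows that
\[
R=2\kappa\Big(t^{-1}\sum_{i<n}u_{ii}+u_{nn}\Big)\le C/h.
\]
Hence $d\le Ct^{n-1}h^{-n}$, that is, $h^nt^{2-n}d\le Ct\le Cb$.
\end{proof}

The next inequality will be used at the boundary. It depends on the choice of the exponent $\frac12$.

\begin{lem}\label{half}
Let $\cH(x)$ and $\cK(y)$ be smooth and positive, and put $p=\nabla\log\cH$, $q=\nabla\log\cK$. At a local maximum of $d^{1/2}\cH/\cK$,
\[
(1-2\theta)|p-q|^2+\frac{L\cH}{\cH}-\frac{L^*\cK}{\cK}\le\frac M2d^{-\theta}.
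\]
\end{lem}

\begin{proof}
At such a point $\nabla F=2(q-p)$. By \eqref{dual} and \eqref{LF},
\[
0\ge2(1-\theta)|p-q|^2-\frac M2d^{-\theta}+\frac{L\cH}{\cH}-|p|^2-\frac{L^*\cK}{\cK}+|q|^2-2\ip{q-p}q .
\]
The lemma follows, since $-|p|^2+|q|^2-2\ip{q-p}q=-|p-q|^2$.
\end{proof}

We also need the standard higher order estimates, as in \cite{TW2,Z}.

\begin{lem}\label{higher}
Let $u$ be a smooth convex solution of $\A_\delta u=f$ in $B_{4r}$ with $|f|+|Du|\le\Lambda$, $\Lambda^{-1}\le d\le\Lambda$ and $\inf_{B_r}w\le\Lambda$. Suppose that each tangent plane of $u$ at a point of $B_{2r}$ lies at least $\Lambda^{-1}$ below $u$ on $\p B_{3r}$. Then $w\le C$ and $D^2u\ge cI$ in $B_r$, and $\|u\|_{W^{4,p}(B_r)}\le C$ for $p<\infty$. The constants depend only on $n,\theta,r,\Lambda,p$. Bounds on the derivatives of $f$ give bounds on all derivatives of $u$ in $B_r$.
\end{lem}

\begin{proof}
The Harnack inequality and H\"older estimate of Caffarelli and Guti\'errez \cite{CG} bound $w$ in $C^\alpha_{loc}(B_{2r})$. The right hand side is handled by the barrier $|x|^2$, since $U^{ii}\ge nd^{1-1/n}$. So $d=\delta+w^{1/(\theta-1)}$ is bounded in $C^\alpha_{loc}$, and $u$ is bounded in $C^{2,\alpha}_{loc}$ by \cite{C2}. Linear elliptic theory gives the rest.
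\end{proof}

\section{Strict convexity}

For $z\in\pom$ let $\nu$ be the inner unit normal, and let $\gamma(z)$ be the multiple of $(D^2\vp(z))^{-1}\nu$ with $\gamma\cdot\nu=1$. By {\it adapted coordinates at $z$} we mean that points are written as $z+x'+x_n\gamma(z)$ with $x'\perp\nu$, and that $\ell_z$ is subtracted from $u$ and $\vp$. These changes are unimodular and uniformly bounded, and they preserve the equation.

In adapted coordinates $\vp_{in}(0)=0$ for $i<n$. So both $\Om$ and $\Om^*=D\vp(\Om)$ have inner normal $e_n$ at $0$. Every $u\in\bS$ satisfies $u\ge0$, $u^*\ge0$, and $u^*=\vp^*$ outside $\Om^*$. Since $u=\vp$ outside $\Om$, the supporting functions of $u$ at $0$ have the form $\tau x_n$ with $\tau\ge0$.

\begin{lem}\label{growth}
Let $u\in\bS$. In adapted coordinates, for $x\in\bom$ and $y\in\overline{\Om^*}$,
\[
u(x)\ge c\big(|x'|^2+(x_n^-)^2\big),\qquad u^*(y)\ge c\big(|y'|^2+(y_n^-)^2\big).
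\]
\end{lem}

\begin{proof}
Let $\hat y=(y',\min\{y_n,0\})$. For $C$ large and $\eps$ small, the point $\zeta=\eps\hat y-C\eps^2|\hat y|^2e_n$ is not in $\Om$. Hence
\[
u^*(y)\ge\zeta\cdot y-\vp(\zeta)\ge(\eps-C'\eps^2)|\hat y|^2.
\]
This proves the second inequality. The first follows by exchanging the roles of $u$ and $u^*$.
\end{proof}

Next we use a volume argument of Caffarelli \cite{C3}. Let $\mu[u]$ denote the Monge--Amp\`ere measure. For $x\in\Om$ and small $H>0$, let $P$ be the simplex whose vertices are $x$, $0$, and the $n-1$ points of $\pom$ near $0$ with $x'=\sqrt H e_i$, $i<n$. Let $P'$ be the image of $P$ under the dilation by $\frac12$ about its centroid.

\begin{lem}\label{simplex}
Let $\ell$ support $u\in\bS$ at $x$, and suppose $u(0)-\ell(0)\le H$. If $\mu[u]\ge m\,dx$ on $P'$, then $m|P|^2\le CH^n$.
\end{lem}

\begin{proof}
The restriction $g(x')$ of $u-\ell$ to $\pom$ is nonnegative and has bounded Hessian. So $g(x')\le g(x')+g(-x')\le2H+C|x'|^2$. By convexity $0\le u-\ell\le CH$ on $P$. If $|P|>0$, we map $P$ to a standard simplex and bound the gradient on $P'$. This gives $\mu[u](P')\le CH^n/|P|$.
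\end{proof}

\begin{prop}\label{limit}
Let $u^{(l)}$ be convex functions in $Q$, smooth in $\Om$, that converge uniformly to $u\in\bS$. Suppose that in $\Om$
\[
\A_{\delta_l}u^{(l)}=f^{(l)},\qquad \det D^2u^{(l)}\ge m>0,
\]
where $\delta_l\to\delta$, the $f^{(l)}$ are uniformly bounded, and $f^{(l)}\to f$ in $C^\infty_{loc}(\Om)$. Suppose also that
\begin{equation}\label{vi}
\limsup_{l\to\infty}\int_\Om\mathcal E[u^{(l)}]\le\int_\Om f(\vp-u).
\end{equation}
Then $u^{(l)}\to u$ in $C^\infty_{loc}(\Om)$, and $u$ is a $\delta$-solution.
\end{prop}

\begin{proof}
After decreasing $m$, we have $\mu[u]\ge m\,dx$ in $\R^n$. Let $\ell$ support $u$ at $x\in\Om$, and let $\mathcal C=\{u=\ell\}$.

We claim that $\mathcal C\subset\Om$. Otherwise $\mathcal C$ contains a point of $\pom$, and we use adapted coordinates there. If $x_n=0$, then $u(x)=\ell(x)=0$, which contradicts Lemma \ref{growth}. If $x_n\ne0$, then $|P|\ge c|x_n|H^{(n-1)/2}$ for all small $H$. Lemma \ref{simplex} gives $mx_n^2\le CH$, which fails as $H\to0$. This proves the claim.

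Consequently $\{u<\ell+3\eta\}\subset\subset\Om$ for some $\eta>0$. Lemma \ref{upper}, with $t\equiv1$ and $h=\ell+2\eta-u^{(l)}$, bounds $\det D^2u^{(l)}$ on $\{u<\ell+\eta\}$ for large $l$. So the density of $\mu[u]$ there lies between two positive constants. By Caffarelli's localization theorem \cite{C1}, $\mathcal C$ is a point or has no extreme points in $\{u<\ell+\eta\}$. Being compact, it is a point. Thus $u$ is strictly convex.

By \eqref{coer} and \eqref{vi}, the tensors $a^{ij}$ of $u^{(l)}$ are bounded in $L^1(\Om)$. So are the functions $w$, since $U^{ii}\ge nm^{1-1/n}$. Lemma \ref{higher} now gives the smooth convergence and properties (a), (b). Fatou's lemma gives $a^{ij}\in L^1$. Finally, for compact $K\subset\Om$, \eqref{coer} yields
\[
\int_K\mathcal E[u^{(l)}]\le\int_\Om\mathcal E[u^{(l)}]+C|\Om\setminus K|^{1-\theta}.
\]
Letting $l\to\infty$ and then $K\uparrow\Om$, we obtain (c).
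\end{proof}

\section{Approximation}

We construct $\delta$-solutions by penalizing $u-\vp$ outside $\Om$, as in \cite{TW2}. To avoid an outer boundary we work with periodic perturbations of $\vp$. The periodic Abreu equation was solved in \cite{FS}.

\begin{lem}\label{torus}
Let $0<\delta\le\delta_0$. Let $g$ and $q\ge0$ be smooth periodic functions with $q\not\equiv0$. Then there is a smooth convex $u$ such that $u-\vp$ is periodic, $d>\delta$, and
\begin{equation}\label{pen}
\A_\delta u=\A_\delta\vp+g+q(u-\vp).
\end{equation}
\end{lem}

\begin{proof}
Replace $g$ by $\tau g$ with $0\le\tau\le1$. For $\tau=0$ we have the solution $\vp$. By \eqref{conc} the linearized operator is elliptic, self-adjoint and negative definite on periodic functions. So the set of solvable $\tau$ is open.

For closedness, note that $u-\vp$ is periodic and $D^2(u-\vp)\ge-CI$. Hence $|D(u-\vp)|\le C$. Integrating the equation gives $\int_Qq(u-\vp)=-\tau\int_Qg$. So $u-\vp$ and the right hand side of \eqref{pen} are bounded independently of $\tau$. Lemma \ref{upper}, applied in the sections of $u$ of height $1$, bounds $d$ from above. At a minimum point of $u-\vp$ we have $d\ge2\delta_0$, and so $w\le C$ there. Lemma \ref{higher}, in a large ball, now bounds $w$ and all derivatives of $u-\vp$.
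\end{proof}

\begin{prop}\label{exist}
For $0<\delta\le\delta_0$ there exists a $\delta$-solution.
\end{prop}

\begin{proof}
Choose $\zeta_l\in C_0^\infty(\Om)$ with $0\le\zeta_l\le1$ and $\zeta_l=1$ on $\{\rho>1/l\}$. Let $q_0\ge0$ be smooth and periodic, with zero set $\bom$ in $Q$. Let $u^{(l)}$ solve \eqref{pen} with $q=lq_0$ and $g=g^{(l)}=\zeta_l(f-\A_\delta\vp)$. As in the last proof, $u^{(l)}-\vp$ is bounded in $C^1$, now uniformly in $l$.

Let $a_\vp^{ij}$ be the tensor $a^{ij}$ of $\vp$. Multiplying \eqref{pen} by $\vp-u^{(l)}$ gives
\begin{equation}\label{energy}
\int_Q\big[\mathcal E[u^{(l)}]-a_\vp^{ij}(\vp-u^{(l)})_{ij}\big]+l\int_Qq_0(u^{(l)}-\vp)^2=\int_\Om g^{(l)}(\vp-u^{(l)}).
\end{equation}
The first integrand is nonnegative by concavity. Hence a subsequence converges uniformly on $Q$ to some $u\in\bS$.

Let $\zeta\in C_0^\infty(Q)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\bom$. By \eqref{energy},
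\[
\int\zeta\mathcal E[u^{(l)}]\le\int_Q\big[\p_{ij}(\zeta a_\vp^{ij})+g^{(l)}\big](\vp-u^{(l)})\longrightarrow\int_\Om f(\vp-u).
\]
By \eqref{coer}, the part of the left hand side outside $\Om$ is at least $-C|\operatorname{supp}\zeta\setminus\Om|^{1-\theta}$. Shrinking the support of $\zeta$, we get \eqref{vi}. Proposition \ref{limit} applies with $m=\delta$.
\end{proof}

\section{Boundary estimates}

Let $u$ be a $\delta$-solution with $0\le\delta\le\delta_0$. Fix $s_0>0$ such that $2s_0x_n\le\vp$ outside $\Om$, in adapted coordinates at every $z\in\pom$. For $0<s\le s_0$ the set $\{u<2sx_n\}$ lies in $\Om$. We denote its height by
\[
b_s(z)=\sup\{x_n\ |\ u(x)<2sx_n\}\le\operatorname{diam}\Om,
\]
with $b_s(z)=0$ if the set is empty. We also write
\[
\phi_z(t)=(u-\ell_z)(z+t\gamma(z)).
\]
For a fixed small $t_0$, the pairs $(z,t)\in\pom\times[0,t_0]$ are coordinates near $\pom$. In this section constants may depend on $s$, but not on $\delta$.

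\begin{lem}\label{key}
If $b>0$ and $b\ge b_s(z)$, then for $0<t\le t_0$,
\begin{equation}\label{slope}
\phi_z'(t)\ge c\min\Big\{1,\ t\sqrt{d(z+t\gamma(z))/b}\Big\}.
\end{equation}
\end{lem}

\begin{proof}
We use adapted coordinates at $z$. The proof has three steps.

(i) On $\{u<2sx_n\}$, Lemma \ref{growth} gives $|x'|^2\le Cx_n$ and
\[
c|y'|^2\le u^*(y)\le x\cdot y\le|x'||y'|+Cx_n.
\]
Hence $|y'|^2\le Cx_n$. Apply Lemma \ref{upper} with $h=2sx_n-u-\eta$ and $t=x_n$, and let $\eta\to0$. We obtain
\begin{equation}\label{rough}
x_n^2\,d\le Cb\qquad\text{on }\{u<sx_n\}.
\end{equation}

(ii) Let $k=y_n+Au^*(y)$. In $\Om$ we have $y_n\ge-C|y|^2$, and $y\neq0$ by strict convexity. So by Lemma \ref{growth} we can fix $A\ge1$ such that $k>0$ in $\Om$. We claim that
\begin{equation}\label{fine}
(sx_n-u)^2\,d\le Cb\,k^2\qquad\text{on }\{u<sx_n\}.
\end{equation}
Let $h=sx_n-u-\eta$ with $\eta>0$, so that $\{h>0\}\subset\subset\Om$. On this set $Lh=-n$, $L^*k=nA$, and
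\begin{equation}\label{cross}
\ip{\nabla h}{\nabla k}=(se_n-y)\cdot(e_n+Ax)=s-k+A(sx_n-u)\ge s-k.
\end{equation}
Choose $N$ with $(1-2\theta)sN/4\ge nA+1$, and set
\[
\cH=e^{Nh}-1,\qquad \cK=1-e^{-Nk},\qquad k_0=\tfrac12\min\{s,N^{-1},M^{-1}\}.
\]
It suffices to show that $d\,\cH^2/\cK^2\le Cb$ at a maximum point of this function in $\{h>0\}$. If $k\ge k_0$ there, this follows from \eqref{rough}.

Suppose $k<k_0$. Put $\alpha=1-e^{-Nh}\le1$ and $\beta=e^{Nk}-1\le2Nk\le1$. In the notation of Lemma \ref{half}, $p=N\nabla h/\alpha$ and $q=N\nabla k/\beta$, and that lemma reads
\[
(1-2\theta)|p-q|^2+\alpha|p|^2+\beta|q|^2-\frac{nN}\alpha-\frac{nAN}\beta\le\frac M2d^{-\theta}.
\]
On the other hand, by \eqref{cross} and $\alpha,\beta\le1$,
\[
\frac{sN^2}2\Big(\frac1\alpha+\frac1\beta\Big)\le(\alpha+\beta)\ip pq\le|p-q|^2+\frac32\big(\alpha|p|^2+\beta|q|^2\big).
\]
By the choice of $N$, these inequalities give $N/\beta\le\frac M2d^{-\theta}$. So $d^\theta\le Mk<1$. This is impossible if $\theta=0$. If $\theta>0$ it gives $d\le d^{2\theta}\le M^2k^2$, and then $d\,\cH^2/\cK^2\le Ch^2\le Cb$. Letting $\eta\to0$ proves \eqref{fine}.

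(iii) Let $x=te_n$. If $\phi_z(t)\ge st/2$, then $\phi_z'(t)\ge s/2$ by convexity. Otherwise $sx_n-u\ge st/2$, while $k=\phi_z'+A(t\phi_z'-\phi_z)\le C\phi_z'$. So \eqref{slope} follows from \eqref{fine}.
\end{proof}

\begin{lem}\label{bdry}
There is $\delta_1\in(0,\delta_0]$, depending only on the data, such that the following holds for $0\le\delta\le\delta_1$. If $b>0$ and $b_s(z)\le b$ for all $z$ near $z_0\in\pom$, then
\[
m(z_0):=\liminf_{\Om\ni x\to z_0}d(x)\ge c/b.
\]
\end{lem}

\begin{proof}
We first describe the functions $\psi$ to be used in Lemma \ref{comp}. Suppose $\alpha\in C^\infty(\pom)$ and $\phi_z(t)>\frac12\alpha(z)t^2$ for all $z$ and $0<t<t_1$. Using a cut-off function, we find $\psi\in C^\infty(\bom)$ with $\psi<u$ in $\Om$ and
\[
\psi(x)=\ell_z(x)+\tfrac12\alpha(z)t^2\qquad\text{for }x=z+t\gamma(z)\text{ near }\pom .
\]
Then $\psi-\vp=O(\rho^2)$. In adapted coordinates, $D^2\psi(z)$ is $D^2\vp(z)$ with its last diagonal entry replaced by $\alpha(z)$. So if $\alpha(z)>0$, then $D^2\psi(z)>0$ and $\det D^2\psi(z)\ge c\alpha(z)$.

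Next we show that $w$ is bounded. For $\delta=0$ this follows from (a). For $\delta>0$, \eqref{slope} with $s=s_0$ and $b=\operatorname{diam}\Om$ allows $\alpha\equiv c\sqrt\delta$. If $\delta_1$ is small, then $D^2\psi>0$ and $\det D^2\psi>2\delta$ in a strip along $\pom$. Take $\beta=K'-K|x|^2$. Choose $K$ so that $U^{ij}\beta_{ij}\le f$, and then $K'$ so that $\beta\ge\delta^{\theta-1}$ in $\Om$ and $\beta\ge w$ outside the strip. Where $w>\beta$ we have $d<2\delta$. So $w\le\beta$ by Lemma \ref{comp}.

Now let $0<m<m(z_0)$. By \eqref{slope}, $\phi_z(t)\ge c\sqrt{m/b}\,t^2$ for $z$ near $z_0$ and small $t$. Also $\phi_z\ge0$ for every $z$. Taking $\alpha$ negative away from $z_0$, we obtain $\psi$ with $D^2\psi(z_0)>0$ and
\[
\det D^2\psi(z_0)\ge3m',\qquad m'=c\sqrt{m/b}.
\]
We claim that $m(z_0)\ge m'$. We may assume $m'>\delta$. For small $\eta$ and $r$, the function $\tilde\psi=\psi-\eta|x-z_0|^2$ satisfies $D^2\tilde\psi>0$ and $\det D^2\tilde\psi\ge2m'$ in $\Om\cap B_r(z_0)$. Let
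\[
\beta=(m'-\delta)^{\theta-1}+K(u-\tilde\psi).
\]
As $w$ is bounded, $\{w>\beta\}\subset B_r(z_0)$ for large $K$. On this set $d<m'$, and so
\[
U^{ij}\beta_{ij}\le-Kn(2^{1/n}-1)\inf_\Om d\le f
\]
for large $K$. Lemma \ref{comp} gives $w\le\beta$. Letting $x\to z_0$ proves the claim.

If $m(z_0)$ is finite, we let $m\uparrow m(z_0)$ and get $m(z_0)\ge c\sqrt{m(z_0)/b}$. The lemma follows.
\end{proof}

\begin{prop}\label{zero}
There exists a $0$-solution with $d\ge c$ in $\Om$.
\end{prop}

\begin{proof}
Let $u$ be a $\delta$-solution with $\delta>0$ small, and let $m=\inf_\Om d$. Lemma \ref{bdry}, with $s=s_0$ and $b=\operatorname{diam}\Om$, gives $\limsup w\le C$ at $\pom$. Since $U^{ii}\ge nm^{1-1/n}$, the function $w+Cm^{1/n-1}|x|^2$ is a subsolution of $U^{ij}\p_{ij}$. Therefore
\[
m^{\theta-1}\le\sup_\Om w\le C+Cm^{1/n-1}.
\]
As $\theta<1/n$, we get $m\ge c$ independently of $\delta$. Now let $\delta\to0$ in Proposition \ref{exist}, and apply Proposition \ref{limit} to a uniformly convergent subsequence.
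\end{proof}

\section{The boundary condition}

\begin{prop}\label{C1}
Every $0$-solution belongs to $C^1(\R^n)$. In particular it satisfies \eqref{bc}.
\end{prop}

\begin{proof}
Since $u$ is convex, it suffices to prove differentiability on $\pom$. Suppose it fails at some point. In adapted coordinates there, $u\ge\tau x_n$ for some $\tau>0$. In this proof constants may depend on $\tau$. By Lemma \ref{growth}, the Lipschitz bound and the boundary values,
\begin{equation}\label{shape}
c(|x|^2+|x_n|)\le u\le C(|x|^2+|x_n|)\qquad\text{in }\bom.
\end{equation}

(i) {\it Decay of $w$ along the boundary.} For $z\in\pom$, the last adapted coordinate at $z$ is an affine function $\lambda_z$ of $x$, and
\[
|\lambda_z(x)-x_n|+|\ell_z(x)|\le C(|z||x|+|z|^2).
\]
Fix $s$ small. On $\{u<\ell_z+2s\lambda_z\}$, \eqref{shape} gives $|x|^2+|x_n|\le C(|z||x|+|z|^2)$. Hence $|x|\le C|z|$ and $|x_n|\le C|z|^2$ there, and so $b_s(z)\le C|z|^2$. By Lemma \ref{bdry},
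\begin{equation}\label{wb}
\limsup_{x\to z}w(x)\le C|z|^{2(1-\theta)}\qquad\text{for all }z\in\pom.
\end{equation}

(ii) {\it Decay of $w$ in the interior.} For small $\eps>0$, the function $\beta=u+\eps x_n-\eps|x|^2$ also satisfies \eqref{shape}. The limit points of $Du$ at $0$ lie in $N_u(0)$. So $\beta_n\ge\eps/2$ in $\Om\cap B_r$ for small $r$. Put
\[
R(\beta)=\beta\log(1/\beta),\qquad\Gamma=R^{1-\theta}.
\]
For small $\beta$ we have $\Gamma'\ge1$ and $-\Gamma''/\Gamma'\ge1/R$. Let $K\ge1$. At a point of $\Om\cap B_r$ where $w>K\Gamma(\beta)$ we have $Rd<1/K$, and therefore
\begin{align*}
L\Gamma(\beta)&\le\Gamma'\Big[n-u^{ij}\Big(2\eps\delta_{ij}+\frac{\beta_i\beta_j}R\Big)\Big]\\
&\le\Gamma'\big[n-c(Rd)^{-1/n}\big]\le-1
\end{align*}
if $K$ is large. Since $Lw=f/d$ is bounded, $w-K\Gamma(\beta)$ has no positive interior maximum for large $K$. By \eqref{wb} and the boundedness of $w$, its upper limit on $\p(\Om\cap B_r)$ is nonpositive for large $K$. Thus $w\le K\Gamma(\beta)$, that is,
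\begin{equation}\label{blow}
d\ge\frac c{\beta\log(1/\beta)}\qquad\text{in }\Om\cap B_r.
\end{equation}

(iii) {\it The contradiction.} Let $\phi(t)=u(te_n)$ and $H=t\phi'(t)-\phi(t)>0$. Then $H=o(t)$ as $t\to0$, and $H=u(0)-\ell(0)$ for the tangent plane $\ell$ at $x=te_n$. The simplex in Lemma \ref{simplex} has volume $tH^{(n-1)/2}/n!$. On $P'$ we have $|x'|^2\le H$ and $ct\le x_n\le t$. So for small $t$, $P'\subset\Om\cap B_r$ and $\beta\le Ct$ on $P'$. Lemma \ref{simplex} and \eqref{blow} give
\[
\Big(\frac{\phi(t)}t\Big)'=\frac H{t^2}\ge\frac c{t\log(1/t)}.
\]
The right hand side is not integrable at $0$. This contradicts $\phi(t)/t\ge0$.
\end{proof}

Theorem \ref{T1} follows from Propositions \ref{zero} and \ref{C1} and Lemma \ref{verif}.

\section{Boundary regularity in dimension 2}

Let $n=2$ and $\delta=0$. With $\zeta_l$ as in Section 5, consider the right hand sides
\begin{equation}\label{path}
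\A_0\vp+\tau\zeta_l(f-\A_0\vp)\in C^\infty(\bom),\qquad 0\le\tau\le1,\quad l\ge1 .
\end{equation}
Let $\mathcal U$ be the family of the corresponding solutions from Theorem \ref{T1}. By Propositions \ref{limit} and \ref{C1}, every sequence in $\mathcal U$ has a subsequence converging uniformly, and in $C^\infty_{loc}(\Om)$, to a strictly convex $C^1$ function. By convexity the gradients then converge uniformly. So $Du$ has a uniform modulus of continuity on $\bom$ for $u\in\mathcal U$, and all interior estimates are uniform. Constants in this section may depend on $\mathcal U$.

We derive a priori estimates for those $u\in\mathcal U$ which are smooth on $\bom$ with $D^2u>0$ on $\bom$.

Parametrize each component of $\pom$ by $z(r)$ with $\vp_{ij}\dot z_i\dot z_j=1$, and put $p(r)=D\vp(z(r))$. We rescale $\nu$ and $\gamma$ so that they are obtained from $\dot z$ and $\dot p$ by the same rotation through a right angle. Then $(\dot z,\gamma)$ and $(\dot p,\nu)$ are dual bases of determinant $\pm1$. For $x$ near $\pom$ and $y=Du(x)$, write
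\[
x=z(r)+t\gamma(r),\qquad y=p(\bar r)+\sigma\nu(\bar r),\qquad \xi=\bar r-r .
\]
We work in the strip $\{0<t<t_1\}$. There $\sigma>0$, and $\sigma+|\xi|$ is uniformly small when $t_1$ is small. With $z=z(r)$ and $\bar z=z(\bar r)$, define
\[
v(x)=u(x)-\ell_{z}(x),\qquad v^*(y)=u^*(y)-\bar z\cdot y+\vp(\bar z).
\]
Both are positive by strict convexity. We have $Dv=y-p(r)$ and $D_yv^*=x-\bar z$. Hence
\begin{equation}\label{Lv}
Lv=2-(1+O(t))A,\qquad L^*v^*=2-(1+O(\sigma))A^*,
\end{equation}
where $A=u^{ij}\dot p_i(r)\dot p_j(r)$ and $A^*=u_{ij}\dot z_i(\bar r)\dot z_j(\bar r)$. By Taylor expansion,
\begin{align*}
v+v^*&=(x-\bar z)\cdot(y-p(r))+\vp(\bar z)-\ell_z(\bar z)\\
&=t\sigma(1+O(\xi))-\tfrac12\xi^2(1+O(t+\sigma+|\xi|)),\\
v_t&=(y-p(r))\cdot\gamma(r)=\sigma(1+O(\xi))+O(\xi^2).
\end{align*}
The first identity gives $\xi^2\le Ct\sigma$. Since $d\ge c$, Lemma \ref{key} gives $v_t\ge ct$. It follows that
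\begin{equation}\label{rel}
\begin{gathered}
t+|\xi|\le C\sigma,\qquad v\ge ct^2,\qquad v_t=\sigma(1+O(\sigma)),\\
v+v^*+\tfrac12\xi^2=t\sigma(1+O(\sigma)).
\end{gathered}
\end{equation}
On $\pom$, the Hessian of $u$ in the basis $(\dot z,\gamma)$ is $\operatorname{diag}(1,d)$. So
\begin{equation}\label{lim}
\sigma/t,\quad 2v/t^2,\quad 2v^*/t^2\ \longrightarrow\ d\qquad\text{as }t\to0.
\end{equation}

In the next two lemmas we choose first $\alpha>0$ small, then $t_1$ small, and finally $K\ge1$ large.

\begin{lem}\label{up2}
In the strip, $d\le(1+K\sigma^\alpha)\,2v^*/t^2$.
\end{lem}

\begin{proof}
Let $\eps=K\sigma^\alpha$, $\cK_1=\sqrt{2v^*}$, $\cK_2=\sqrt{1+\eps}$ and $\cK=\cK_1\cK_2$. The function $d^{1/2}t/\cK$ tends to $1$ at $\pom$ by \eqref{lim}. It is at most $1$ on $\{t=t_1\}$ for large $K$. Suppose it has an interior maximum greater than $1$. At that point put
\[
S=A^*+\frac{|\nabla v^*|^2}{2v^*}.
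\]
Since $|\det(\dot z(\bar r),x-\bar z)|=t(1+O(\sigma))$, we have
\begin{equation}\label{S}
S\ge2(1-C\sigma)\sqrt{d\,t^2/(2v^*)}\ge2(1-C\sigma)\sqrt{1+\eps}.
\end{equation}
Expand the coordinate vectors in the basis $\dot z(\bar r)$, $x-\bar z$. Since $v^*+|x-\bar z|^2\le Ct\sigma$, we get $\Delta u\le C\sigma S/t$. Also $u^{ii}=\Delta u/d\le t^2\Delta u/(2v^*)$. Therefore
\[
\frac{v^*|\nabla\sigma|^2}{\sigma^2}\le CS,\qquad v^*\Big(\frac{|L^*\sigma|}\sigma+\frac{|Lt|}t+Md^{-\theta}\Big)\le C\sigma S.
\]
By \eqref{Lv}, $-2v^*L^*\cK_1/\cK_1\ge(1-C\sigma)S-2$. The function $\cK_2$ is concave in $\sigma$, and $\sigma\cK_2'/\cK_2=\frac{\alpha\eps}{2(1+\eps)}$. Thus Lemma \ref{half} with $\cH=t$, multiplied by $2v^*$, gives
\[
\Big(1-C\sigma-\frac{C\alpha\eps}{1+\eps}\Big)S\le2.
\]
Combining this with \eqref{S}, we obtain
\[
1-C\sigma-\frac{C\alpha\eps}{1+\eps}\le\frac1{\sqrt{1+\eps}}\le1-\frac\eps{2(1+\eps)}.
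\]
As $\eps/(1+\eps)\ge\sigma^\alpha/2$, this is false for small $\alpha$ and $t_1$.
\end{proof}

\begin{lem}\label{low2}
Let $\tilde t=t-t^{3/2}$ and $X=K\sigma(\tilde t/v)^{1-\alpha}$. In the strip,
\[
1/d\le(1+X)\,2v/\sigma^2 .
\]
\end{lem}

\begin{proof}
Put
\[
\omega=1/d,\qquad Y=Kv^\alpha\tilde t^{\,1-\alpha},\qquad Z=v+\sigma Y=v(1+X),\qquad W=2Z/\sigma^2 .
\]
By \eqref{lim}, $\limsup\omega/W\le1$ at $\pom$. Also $\omega\le W$ on $\{t=t_1\}$ for large $K$. Suppose $\omega/W$ has an interior maximum greater than $1$. Since $\omega=w^{1/(1-\theta)}$ is a convex function of $w$ and $d\ge c$, we have $L\omega\ge-C\omega$. So at the maximum point
\[
LW\ge-CW,\qquad\nabla F=-\nabla\log W .
\]

Regard $B=\log W$ as a function of $x$ and $\sigma$, and let $L_x,\nabla_x$ act with $\sigma$ fixed. By \eqref{dual},
\[
\frac{LW}W=\frac{L_xW}W+B_\sigma\ip{\nabla_xB}{\nabla\sigma}+2\ip{\nabla_xB_\sigma}{\nabla\sigma}+B_{\sigma\sigma}|\nabla\sigma|^2+B_\sigma L^*\sigma .
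\]
With $\lambda=X/(1+X)$, $V=\ip{\nabla v}{\nabla\sigma}/\sigma$ and $Y'=\ip{\nabla Y}{\nabla\sigma}$, this becomes
\begin{equation}\label{LW}
\begin{aligned}
Z\frac{LW}W={}&Lv+\sigma LY-2V-\lambda(V+Y')\\
&+(2-\lambda^2)\frac{Z|\nabla\sigma|^2}{\sigma^2}+(\lambda-2)\frac{ZL^*\sigma}\sigma .
\end{aligned}
\end{equation}
We have $D_y\sigma=\gamma(r)+O(\sigma)$, so $V=1+O(\sigma)$. In dimension 2,
\begin{equation}\label{two}
\omega\,u_{ij}\gamma_i\gamma_j=A,\qquad\omega\Delta u=u^{ii}.
\end{equation}
Since $2Z/\sigma^2\le\omega\le C$, we have $Z\le C\sigma^2$, and the second line of \eqref{LW} is at most $A+C\sigma u^{ii}$. Using \eqref{Lv} we conclude that
\begin{equation}\label{LY}
-\sigma LY+\lambda(V+Y')\le C\sigma(1+u^{ii}).
\end{equation}

Let $q=v/\tilde t$, so that $ct\le q\le C\sigma$. Then
\[
-\frac{\sigma LY}X=-\alpha Lv-(1-\alpha)qL\tilde t+\alpha(1-\alpha)v|\nabla\log q|^2 .
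\]
Here
\[
-Lv\ge\tfrac12A-2,\qquad -L\tilde t\ge\tfrac34t^{-1/2}|\nabla t|^2-Cu^{ii},\qquad u^{ii}\le C(A+|\nabla t|^2).
\]
Divide \eqref{LY} by $X$ and use $\sigma/X\le q^{1-\alpha}$. All error terms are then bounded by $Cq^{1-\alpha}(1+A+|\nabla t|^2)$. Since $q^{1-\alpha}\le Cqt^{-\alpha}$ and $\alpha<\frac12$, they are absorbed when $t_1$ is small, and we obtain
\begin{equation}\label{last}
\alpha\Big(\frac A4+\frac v2|\nabla\log q|^2\Big)+\frac{V+Y'}{1+X}\le3\alpha .
\end{equation}
Put $j=v/(t\sigma)$. We have $V\ge\frac14$ and $Y'\ge Y/(4t)=Xj/4$. So \eqref{last} gives $(1+Xj)/(1+X)\le12\alpha$. Hence $1+X\ge1/(12\alpha)$ and $j\le12\alpha$. The latter implies $\p_t\log q\ge\sigma/(4v)$, and therefore
\[
A\,|\nabla\log q|^2\ge\omega\,(\p_t\log q)^2\ge\frac{1+X}{8v}.
\]
Now \eqref{last} gives $\frac14\sqrt{1+X}\le3$. This is a contradiction for $\alpha<12^{-3}$.
\end{proof}

\begin{lem}\label{C2}
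We have $cI\le D^2u\le CI$, and $D^2u$ has a uniform modulus of continuity on $\bom$.
\end{lem}

\begin{proof}
Let $j=v/(t\sigma)$ and $j^*=v^*/(t\sigma)$. Lemmas \ref{up2} and \ref{low2} and \eqref{rel} give
\[
1\le4jj^*(1+C\sigma^\alpha)(1+C\sigma^\alpha j^{\alpha-1}),\qquad j+j^*+\frac{\xi^2}{2t\sigma}=1+O(\sigma).
\]
It follows first that $j\ge c$, and then that $4jj^*\ge1-C\sigma^\alpha$. Hence
\begin{equation}\label{pinch}
|j-\tfrac12|+|j^*-\tfrac12|\le C\sigma^{\alpha/2},\qquad \xi^2\le Ct\sigma^{1+\alpha}.
\end{equation}
Thus $tv_t/v=2+O(\sigma^{\alpha/2})$. In a thinner strip this gives $v\le Ct^{3/2}$, and so $\sigma\le Cv/t\le Ct^{1/2}$. The function $g=2v/t^2$ then satisfies $|\p_t\log g|\le Ct^{\alpha/4-1}$. Hence $c\le g\le C$ and $\sigma\le Ct$. The two lemmas now give $c\le d\le C$.

By \eqref{pinch},
\[
|v_r|=|(y-p(r))\cdot(\dot z+t\dot\gamma)|\le C(|\xi|+t\sigma)\le Ct^{1+\alpha/2}.
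\]
So $|Dg|\le Ct^{\alpha/2-1}$, and $g$ is bounded in $C^{\alpha/2}$ up to the boundary. Now $u=\ell_{z(r)}(x)+\frac12gt^2$, and the first term is a fixed smooth function of $x$. Therefore $D^2u$ is uniformly H\"older continuous and positive definite on $\pom$. Moreover the second order Taylor polynomial $P_z$ of $u$ at $z\in\pom$ satisfies
\[
|u(x)-P_z(x)|\le C|x-z|^{2+\alpha/2}.
\]

Let $x=z+t\gamma$ with $t$ small. On a fixed ball, the function $\eta\mapsto t^{-2}u(x+t\eta)$ differs from a uniformly convex quadratic polynomial by $O(t^{\alpha/2})$. After subtracting an affine function, Lemma \ref{higher} bounds it in $C^3$. By interpolation, $|D^2u(x)-D^2u(z)|\le Ct^{\alpha/6}$. Together with the interior estimates, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{conc} and Lemma \ref{C2}, the equation has the form
\[
b^{ijkm}(D^2u)\,u_{ijkm}=O(1+|D^3u|^2),
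\]
with strongly elliptic and uniformly continuous coefficients. The $L^p$ estimate for the Dirichlet problem \cite{ADN} gives
\[
\|u\|_{W^{4,p}}\le C\big(1+\|D^3u\|_{L^{2p}}^2\big).
\]
For $\eps>0$, Lemma \ref{C2} lets us write $D^2u=h+h_\eps$ with $\|h\|_{L^\infty}\le\eps$ and $\|h_\eps\|_{C^2}\le C_\eps$. The Gagliardo--Nirenberg inequality $\|Dh\|_{L^{2p}}^2\le C\|h\|_{L^\infty}\|h\|_{W^{2,p}}$ then yields, for small $\eps$,
\begin{equation}\label{W4}
\|u\|_{W^{4,p}(\Om)}\le C_p .
\end{equation}

Fix $l$ in \eqref{path}. Consider the set of $\tau$ for which the solution is smooth on $\bom$ with $D^2u>0$ on $\bom$. It contains $0$. It is open by the implicit function theorem and uniqueness, because the linearized Dirichlet problem is coercive by \eqref{conc}. It is closed by Lemma \ref{C2}, \eqref{W4} and the Schauder estimates of \cite{ADN}. So it contains $\tau=1$.

As $l\to\infty$, the solutions for $\tau=1$ converge to the solution of \eqref{eq}, \eqref{bc}, by Propositions \ref{limit} and \ref{C1} and uniqueness. That solution therefore satisfies \eqref{W4} and $D^2u\ge cI$. If $f\in C^\infty(\bom)$, the Schauder theory gives $u\in C^\infty(\bom)$.
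\end{proof}

\begin{rem}
The dimension enters in an essential way through \eqref{two}. For $n\ge3$, the quantity $u_{nn}/d$ is the determinant of the matrix $(u^{ij})_{i,j<n}$. The term $Lv$ in \eqref{LW} supplies only the trace of this matrix, which does not control it.
\end{rem}

\end{document}
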